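\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\title{Global linearization estimates for random dynamical systems on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{Def}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}_+}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a random $C^k$ diffeomorphism of the circle with Lyapunov exponent $\lambda$, whose rotation number is diophantine of exponent $\sigma$. Malicet proved that if $k$ is large and $f$ is close to rotations, then a deterministic smooth conjugation brings $f$ within $3|\lambda|^{1/2}$ of rotations. We remove the assumption that $f$ is close to rotations. We also show that $k>1+\sigma$ is enough, that the conjugacy is bounded in $C^s$ for every $s<k-\sigma$, and that $3$ can be replaced by any number larger than $1/\sqrt2$. These three thresholds are optimal. For $\lambda=0$ we obtain a sharp finitely differentiable version of the theorem of Fayad and Khanin on commuting diffeomorphisms.
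\end{abstract}

\section{Statement of results}

\subsection{Lyapunov exponent and distance to rotations}

A random walk by circle diffeomorphisms contracts at an exponential rate $\lambda<0$, unless all the maps preserve a common measure. Our aim is a quantitative form of this alternative, in which $|\lambda|$ controls how close to rotations the maps become in a well chosen smooth coordinate.

We write $\T=\R/\Z$ and $\la x\ra=\mathrm{dist}(x,\Z)$. For a real number $k\geq0$, $\|\cdot\|_k$ is the $C^k$ norm on $1$-periodic functions (a H\"older norm if $k$ is not an integer). Elements of $\Diff^k(\T)$ are viewed as increasing diffeomorphisms of $\R$ with $f-Id$ periodic. We set $d_k(f,g)=\|f-g\|_k$ and $r_\alpha=Id+\alpha$, and $\rho(f)\in\R$ is the rotation number. For $k>1$ and $B>0$ let
$$\mathcal B_k(B)=\{f\in\Diff^k(\T):\ \|\ln f'\|_{k-1}\leq B\}.$$
A probability $\mu$ on $\T$ is stationary for a random diffeomorphism $f$ if $\E[f_*\mu]=\mu$. Its Lyapunov exponent is $\lambda=\E\int\ln f'\,d\mu$. We use the arithmetic condition of \cite{Ma}.

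\begin{Def}
A random number $\alpha$ is diophantine of type $(A,\sigma)$, where $A>0$ and $\sigma\geq0$, if $\|\la q\alpha\ra\|_{L^2(\Omega)}\geq Aq^{-\sigma}$ for every integer $q\geq1$.
\end{Def}

The main theorem of Malicet \cite[Theorem 2]{Ma} is the following. There is an integer $r=r(\sigma)$ such that, for every integer $k>r$, if $f$ takes its values in a small $C^k$ neighborhood of the rotations and $\alpha=\rho(f)$ is of type $(A,\sigma)$, then some deterministic $h$ satisfies $\|d_0(hfh^{-1},r_\alpha)\|_{L^2(\Omega)}\leq3|\lambda|^{1/2}$ and $d_{k-r}(h,Id)\leq C\|d_k(f,r_\alpha)\|_{L^2(\Omega)}$. The proof gives a loss $r$ larger than $6\sigma+11$, and it is noted there that $3$ can be lowered to any number above $\sqrt2$. The related theorems in higher dimension, due to Dolgopyat and Krikorian \cite{DK} and to DeWitt \cite{DW}, are also perturbative. In our first theorem $B$ is arbitrary.

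\begin{thm}\label{main}
Let $A,B>0$, $\sigma\geq0$, $c>1/\sqrt2$, and let $k,s$ be real numbers with $1<s<k-\sigma$. There exists $C$ with the following property. Let $f$ be a random diffeomorphism valued in $\mathcal B_k(B)$ such that $\alpha=\rho(f)$ is diophantine of type $(A,\sigma)$, and let $\lambda$ be the Lyapunov exponent of a stationary measure. Then there is a non random $h\in\Diff^s(\T)$ such that
$$\|d_0(hfh^{-1},r_\alpha)\|_{L^2(\Omega)}\leq c\,|\lambda|^{1/2}$$
and
\begin{equation}\label{bounds}
d_s(h,Id)\leq C\,\|d_k(f,r_\alpha)\|_{L^2(\Omega)},\qquad h'\geq 1/C.
\end{equation}
\end{thm}

We deduce it from a statement in which $\lambda$ does not appear. Let $\mathcal H$ be the set of continuous nondecreasing maps $H:\R\to\R$ with $H-Id$ periodic. Define the \emph{defect} of $H$ by
$$D(H)=\E\big[\|H\circ f-H-\alpha\|_0^2\big]^{1/2}.$$
If $H$ is a homeomorphism, then $D(H)=\|d_0(HfH^{-1},r_\alpha)\|_{L^2(\Omega)}$. The next theorem says that smooth conjugacies with bounded norm do almost as well as all topological ones.

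\begin{thm}\label{stab}
Let $A,B,\sigma,k,s$ be as in Theorem \ref{main} and let $\xi>0$. There exists $C$ such that, for every $f$ as in Theorem \ref{main}, some $h\in\Diff^s(\T)$ satisfies \eqref{bounds} and
$$D(h)\leq(1+\xi)\inf_{H\in\mathcal H}D(H).$$
\end{thm}

The constant $1/\sqrt2$, the loss of $\sigma$ derivatives and the condition $k>1+\sigma$ cannot be improved.

\begin{prop}\label{optimal}
(i) Let $c<1/\sqrt2$. There are random diffeomorphisms arbitrarily $C^\infty$ close to rotations, with rotation number of type $(1/5,0)$, such that $D(H)>c|\lambda|^{1/2}$ for all $H\in\mathcal H$.

(ii) There is $A>0$ such that the following holds for all $\sigma\geq0$, $k>1$ and $s>\max(1,k-\sigma)$. For some $B$ there is a sequence of random diffeomorphisms valued in $\mathcal B_k(B)$, with rotation numbers of type $(A,\sigma)$ and $\lambda=0$, whose conjugacies to rotations have derivatives unbounded in $C^{s-1}$.
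\end{prop}

\begin{rem}
We do not treat the endpoints $s=k-\sigma$ and $c=1/\sqrt2$. The constant $C$ comes from a compactness argument and is not explicit.
\end{rem}

\subsection{Commuting diffeomorphisms}

Theorem \ref{stab} has the following deterministic consequence.

\begin{thm}\label{comm}
Let $f_1,\dots,f_m$ be commuting orientation preserving $C^k$ diffeomorphisms of the circle such that $\max_i\la q\rho(f_i)\ra\geq Aq^{-\sigma}$ for all $q\geq1$, where $A>0$. If $k>1+\sigma$, they are simultaneously conjugate to rotations by a diffeomorphism of class $C^s$ for every $s<k-\sigma$.
\end{thm}

For $m=1$ this is the theorem of Katznelson and Ornstein \cite{KO}, which followed the work of Herman \cite{He} and Yoccoz \cite{Yo}; see also \cite{KT}. For $m\geq2$, Moser \cite{Mo} proved linearization near rotations. Fayad and Khanin \cite{FK} proved it globally in class $C^\infty$, and raised the problem of the optimal regularity that guarantees a $C^1$ conjugacy. Recently Petkovi\'c \cite{Pe} obtained a $C^1$ conjugacy for pairs of class $C^k$, $k>2$, and almost every rotation vector, and a $C^{1+\gamma}$ conjugacy for a class of vectors of bounded type.

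Almost every vector of $\T^m$ satisfies the hypothesis of Theorem \ref{comm} for every $\sigma>1/m$. For these vectors $k>1+1/m$ is therefore enough, and the loss is $1/m+\ep$. For $k<1+1/m$ even topological conjugacy can fail \cite{DKN}.

\medskip

The proof has three parts. First, $\inf D(H)^2\leq|\lambda|/2$. This is Pinsker's inequality combined with a form of the inequality between entropy and exponent of Ledrappier \cite{Le} and Crauel \cite{Cr}. Second, if a diophantine family, possibly infinite, preserves a measure, then it is $C^{1+\omega}$ conjugate to rotations. For $k>2$ we follow the strategy of Yoccoz \cite{Yo}, with a substitute for the continued fraction and with a polynomial approximation which gives the threshold $1+\sigma$. For $k<2$ we use random paths in the group, an idea of Deroin, Kleptsyn and Navas \cite{DKN}. Third, we run a KAM scheme which stops when an obstruction is met, as in \cite{Ma}. Its corrections are obtained by smoothing the given map $H$ in the current coordinate. The second part provides the starting point of the scheme.

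\section{Preliminaries}

Except in Section \ref{secopt}, we fix $A,B,\sigma,k,s$ as in Theorem \ref{main}, and $\xi\in(0,1/2)$. Decreasing $k$ and increasing $s$ slightly, we assume that neither is an integer. We choose $\sigma_1$ and $k_1$ with
$$\sigma<\sigma_1,\qquad s+\sigma_1<k_1<k.$$
We write $X\ll Y$ or $X=O(Y)$ if $|X|\leq CY$ with $C$ depending only on the fixed data, and $X\asymp Y$ if $X\ll Y\ll X$. Modulo integer translations, $\mathcal B=\mathcal B_k(B)$ is compact in the $C^1$ topology. Since $f-r_{\rho(f)}$ vanishes somewhere, we have $d_0(f,r_{\rho(f)})\leq\osc(f-Id)\leq1$, and $d_k(f,r_{\rho(f)})\ll1$ on $\mathcal B$.

\subsection{Some $C^k$ estimates}

Fix a real Schwartz function $K$ such that $\hat K$ is supported in $[-1,1]$, $\hat K=1$ near $0$, and
$$\|K\|_{L^1}\leq1+\xi.$$
To construct it, take $V$ with the first two properties, and a Schwartz probability density $P$ with $\hat P$ supported in $[-1,1]$. With $V_L=L^{-1}V(\cdot/L)$, the function $K=P+V_L-V_L*P$ works for large $L$, because $\|V_L-V_L*P\|_{L^1}\to0$.

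Let $K_N=NK(N\cdot)$ and $S_N\varphi=K_N*\varphi$. For periodic $\varphi$, $S_N\varphi$ is a trigonometric polynomial of degree at most $N$, and $S_N(Id+\varphi)=Id+S_N\varphi$. For fixed $0\leq a\leq b$ we have the classical estimates
$$\|S_N\varphi\|_b\ll N^{b-a}\|\varphi\|_a,\qquad\|\varphi-S_N\varphi\|_a\ll N^{a-b}\|\varphi\|_b,$$
and Bernstein's inequality $\|S_N\varphi\|_b\ll N^b\|S_N\varphi\|_0$.

The following lemma will settle Theorem \ref{stab} when the defect is not small.

\begin{lem}\label{soft}
For every $t\in(0,1)$ there is $C_t$ such that, for every random $f$ in $\mathcal B$ and every $H\in\mathcal H$, some smooth $h$ satisfies $h'\geq t$, $d_s(h,Id)\leq C_t$ and $D(h)\leq D(H)+2t$.
\end{lem}

\begin{proof}
Assume $H(0)=0$. Let $p$ be a smooth probability density supported in $[1,2]$, let $L\geq B$ and $p_L=L^{-1}p(\cdot/L)$, and set
$$h_1(x)=\int H(x+e^{-v})p_L(v)\,dv.$$
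This is a convolution with a fixed smooth kernel, so $d_s(h_1,Id)$ is bounded in terms of $L$. The point $f(x+e^{-v})$ lies between $f(x)+e^{-v-B}$ and $f(x)+e^{-v+B}$. Moreover $H$ is monotone and varies by $1$ on $[f(x),f(x)+1]$. Hence
$$\Big|\int H(f(x+e^{-v}))p_L(v)\,dv-h_1(f(x))\Big|\leq\|p_L(\cdot+B)-p_L\|_{L^1}\ll1/L.$$
The integral on the left is within $\|H\circ f-H-\alpha\|_0$ of $h_1(x)+\alpha$. So $D(h_1)\leq D(H)+t$ for large $L$. Take $h=(1-t)h_1+t\,Id$, and use the convexity of $D$ together with $D(Id)\leq1$.
\end{proof}

\subsection{Cohomological equation}

We need to lose only $\sigma_1$ derivatives in the uniform norm. The tool is the next lemma, whose proof is the usual counting argument for dissociated sets. We will apply it with the remark that
\begin{equation}\label{multiple}
\text{if }\la x\ra>0,\text{ then }j=\lfloor1/(2\la x\ra)\rfloor\text{ satisfies }\la jx\ra\geq1/4.
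\end{equation}

\begin{lem}\label{equi}
Let $N\geq2$ and $\Gamma\subset\R$. Assume that for each integer $1\leq q\leq N$ some $\gamma\in\Gamma$ satisfies $\la q\gamma\ra\geq1/4$. Then there is a finitely supported probability $\nu$, carried by sums of $O((\ln N)^4)$ elements of $\Gamma$, such that $|\hat\nu(q)|\leq1/(4N^2)$ for all integers $0<|q|\leq N$.
\end{lem}

\begin{proof}
Let $R\ll\ln N$ be the least positive integer with $2^R>RN+1$. As long as possible, choose an integer $q_j\in[1,N]$ with $\la q_j\gamma_i\ra<1/(4R)$ for all $i<j$, and then $\gamma_j\in\Gamma$ with $\la q_j\gamma_j\ra\geq1/4$.

Suppose that $R$ steps can be made. Then two subsets of $\{1,\dots,R\}$ give the same sum of $q_j$'s, so $\sum e_jq_j=0$ with $e_j\in\{0,\pm1\}$ not all zero. For the least $i$ with $e_i\neq0$ we get $\la q_i\gamma_i\ra\leq\sum_{j>i}\la q_j\gamma_i\ra<1/4$, a contradiction.

We thus obtain fewer than $R$ elements $\gamma_i$ such that $\max_i\la q\gamma_i\ra\geq1/(4R)$ for $1\leq q\leq N$. Let $\nu$ be the law of $\sum b_i\gamma_i$, where the $b_i$ are independent binomial variables with parameters $(n,1/2)$. Then $|\hat\nu(q)|\leq\cos^n(\pi/4R)$, and it suffices to take $n$ of order $R^2\ln N$.
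\end{proof}

\begin{lem}\label{cohom}
Let $\alpha$ be of type $(A,\sigma)$ and $N\geq2$. Every trigonometric polynomial $\varphi$ with zero mean and degree at most $N$ satisfies
$$\|\varphi\|_0\ll N^{\sigma_1}\,\E\big[\|\varphi\circ r_\alpha-\varphi\|_0^2\big]^{1/2}.$$
\end{lem}

\begin{proof}
The function $p(a)=\|\varphi\circ r_a-\varphi\|_0$ is subadditive. Let $P=\|p(\alpha)\|_{L^2(\Omega)}$. For each $q\geq 1$ there is $a$ with $\la qa\ra>0$ and $p(a)\leq PA^{-1}q^\sigma\la qa\ra$, since otherwise the diophantine condition would give $\E[p(\alpha)^2]>P^2$. By \eqref{multiple}, Lemma \ref{equi} applies to $\Gamma=\{\gamma:p(\gamma)\leq PN^\sigma/A\}$. The resulting measure satisfies $\|\varphi-\varphi*\nu\|_0\ll(\ln N)^4N^\sigma P$ and $\|\varphi*\nu\|_0\leq\frac12\|\varphi\|_0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $f$ be as in Theorem \ref{main}. The theorem follows from Theorem \ref{stab} and Lemma \ref{pinsker} below. We first prove that the stationary measure is unique, by a maximum principle as in \cite{DKN}.

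\begin{lem}\label{unique}
The random diffeomorphism $f$ has a unique stationary measure.
\end{lem}

\begin{proof}
Suppose that a stationary measure has atoms. Its atoms of maximal mass form a finite set, say of $q$ points, which is almost surely invariant. Then $q\alpha\in\Z$ almost surely, which is excluded.

So two stationary measures have distribution functions $H_1,H_2\in\mathcal H$. Let $W=H_1-H_2$. By stationarity $\E[W\circ f^{-1}]-W$ is constant. Evaluating at a maximum and at a minimum of $W$ shows that this constant is $0$. Hence, almost surely, $f^{-1}$ maps each of the closed sets $\{W=\max W\}$ and $\{W=\min W\}$ into itself.

If $W$ is not constant, these sets are disjoint. Their union in $\R$ then splits into consecutive blocks $I_j$, $j\in\Z$, contained alternately in each of them, with $I_{j+q}=I_j+1$ for some even $q$. Choose $x_j\in I_j$ with $x_{j+q}=x_j+1$, and write $f^{-1}(x_j)\in I_{\pi(j)}$. The map $\pi$ is nondecreasing, preserves parity and commutes with $j\mapsto j+q$. So $\pi(j)=j+p$ for some $p$. Since $q\geq2$, changing one point $x_j$ and its integer translates does not change $p$. Thus $f^{-1}(I_j)\subset I_{j+p}$ for all $j$, and again $q\alpha\in\Z$ almost surely. This contradiction shows that $W$ is constant.
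\end{proof}

\begin{lem}\label{pinsker}
We have $\inf_{H\in\mathcal H}D(H)^2\leq-\lambda/2$.
\end{lem}

\begin{proof}
We conjugate by an average of the cocycle $\ln f'$; compare \cite{Na}. Let $T\varphi=\E[\varphi\circ f]$, $\psi=\E[\ln f']$ and $u_n=\frac1n\sum_{i=0}^{n-1}\sum_{j<i}T^j\psi$. By Lemma \ref{unique},
$$\psi+Tu_n-u_n=\frac1n\sum_{i=0}^{n-1}T^i\psi\longrightarrow\lambda\quad\text{uniformly.}$$
Let $H_n\in\Diff^1(\T)$ have derivative proportional to $e^{u_n}$, and let $F=H_nfH_n^{-1}$. Then $(\ln F')\circ H_n=\ln f'+u_n\circ f-u_n$, so $\E\int_\T\ln F'\,dx\to\lambda$. By Pinsker's inequality,
$$d_0(F,r_\alpha)^2\leq\osc(F-Id)^2\leq\Big(\frac12\int_\T|F'-1|\,dx\Big)^2\leq-\frac12\int_\T\ln F'\,dx.$$
Take expectations and let $n\to\infty$.
\end{proof}

\section{Families with an invariant measure}

This section is devoted to the following proposition.

\begin{prop}\label{global}
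Let $\mathcal F\subset\mathcal B$ satisfy $\sup_{f\in\mathcal F}\la q\rho(f)\ra\geq Aq^{-\sigma}$ for all $q\geq1$. Assume that every element of $\mathcal F$ preserves a probability $\mu$. Then $H(x)=\int_0^xd\mu$ is a $C^{1+\omega}$ diffeomorphism for some $\omega>0$.
\end{prop}

\subsection{Words}

As in Lemma \ref{unique}, $\mu$ has no atoms, so $H\in\mathcal H$. On the group generated by $\mathcal F$ and $r_1$ we have $H\circ g=H+\rho(g)$, and $\rho$ is additive.

A \emph{word} $g$ of length $|g|=p$ is a sequence $f_1,\dots,f_p$ of elements of $\mathcal F\cup\mathcal F^{-1}$. Its \emph{initial segments} are $g_i=f_i\circ\dots\circ f_1$, with $g_0=Id$. Its \emph{positions} are $\theta_i=\rho(g_i)$, $0\leq i<p$. We also write $g$ for the map $g_p$, composed with an integer translation when convenient.

\begin{lem}\label{words}
For $N\geq2$ there is a random word $W$, taking finitely many values, such that $|W|\ll N^{\sigma_1}$ and $\mathbb P(\rho(W)\in I)=|I|+O(1/N)$ for every arc $I\subset\T$.
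\end{lem}

\begin{proof}
By \eqref{multiple}, Lemma \ref{equi} applies to $\Gamma=\{\rho(f^j):f\in\mathcal F,\ 1\leq j\leq N^\sigma/A\}$. Conclude by the Erd\H os--Tur\'an inequality, which bounds the discrepancy of $\nu$ by $O(1/N+\sum_{1\leq q\leq N}|\hat\nu(q)|/q)$.
\end{proof}

\subsection{The case $k<2$}

Write $k=1+\tau$, so that $\sigma_1<\tau<1$. Let $\Sigma$ be the support of $\mu$, which is a perfect set. An element $g$ with $\rho(g)=0$ preserves each fiber of $H$. It therefore fixes $\Sigma$ pointwise, and $g'=1$ on $\Sigma$. This applies in particular to commutators.

It follows that $\int\ln f'\,d\mu=0$ when $f\in\mathcal F\cup\mathcal F^{-1}$ has rational rotation number. The same holds when $\rho(f)$ is irrational. Indeed $\frac1n\ln(f^n)'$ then converges uniformly to this integral by unique ergodicity, while $\int_\T(f^n)'dx=1$.

Let $W_n$, $n\geq1$, be independent words given by Lemma \ref{words} with $N=2^n$. Set $Y_n=W_n\circ\dots\circ W_1$ and $u_n=\E[\ln Y_n']$. For a fixed word $g$ and a fixed point $x$, we have $H(gY_nx)=H(x)+\rho(g)+\rho(Y_n)$. So the law of $gY_nx$ gives each arc its $\mu$-measure up to $O(2^{-n})$, and is at Wasserstein distance $O(2^{-n})$ from $\mu$. Since $\ln f'$ is $\tau$-H\"older,
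\begin{equation}\label{koksma}
\E[\ln f'(gY_nx)]=O(2^{-n\tau})\qquad(f\in\mathcal F\cup\mathcal F^{-1}).
\end{equation}
Conditioning on $W_{n+1}$ and using the chain rule, we get $\|u_{n+1}-u_n\|_0\ll2^{-n(\tau-\sigma_1)}$. Thus $u_n$ converges uniformly to a continuous function $u$.

On $\Sigma$ we have $(Y_nf)'=(fY_n)'$, and hence $u_n\circ f+\ln f'=u_n+\E[\ln f'\circ Y_n]$. By \eqref{koksma}, the limit is $\ln f'=u-u\circ f$. Consequently
\begin{equation}\label{cob}
\ln g'=u-u\circ g\quad\text{on }\Sigma,\text{ for every word }g.
\end{equation}

Suppose that $J$ is a component of $\T\setminus\Sigma$. For fixed $g$ and $y$, the event $y\in gY_n(J)$ determines $\rho(Y_n)$ modulo $1$. Hence $\E|gY_n(J)|\ll2^{-n}$. By Jensen's inequality, the sum of $|gY_n(J)|^\tau$ over all $n$ and all initial segments $g$ of $W_{n+1}$ has expectation $O(\sum_n2^{n\sigma_1}2^{-n\tau})$, which is finite. So almost surely $|Y_n(J)|\to0$ and the oscillation of $\ln Y_n'$ on $\overline J$ stays bounded. This contradicts \eqref{cob} at an endpoint of $J$.

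Therefore $\Sigma=\T$, and $e^udx$ is invariant. Now $H$ is a homeomorphism conjugating the group to a dense group of rotations, so the invariant probability is unique. Hence $H$ is $C^1$, and $H'$ is proportional to $e^u$. Finally, the derivatives of all words are uniformly bounded by \eqref{cob}, so $\|u_n\|_\tau\ll2^{n\sigma_1}$. Together with $\|u-u_n\|_0\ll2^{-n(\tau-\sigma_1)}$, this gives $u\in C^{\tau-\sigma_1}$. Proposition \ref{global} is proved in this case.

\subsection{The case $k>2$: a substitute for the convergents}

We will use the standard distortion bound, valid for a word $g$ and an interval $I$:
\begin{equation}\label{dist}
\osc_I\ln g_j'\ll\sum_{i<|g|}|g_i(I)|\qquad(0\leq j\leq|g|).
\end{equation}
The words $w_n$ below play the role of the iterates $f^{q_n}$ of a single map.

\begin{lem}\label{conv}
There are positive numbers $\delta_n$ with $\delta_0=1$, and words $w_n$ with $\rho(w_n)=\delta_n$ for $n\geq1$, such that for all $n\geq0$
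$$\delta_{n+1}\leq\delta_n/3,\qquad1\leq|w_{n+1}|\ll\min\big(\delta_n^{-1},\ \delta_{n+1}\delta_n^{-1-\sigma_1}\big),$$
and the positions of $w_{n+1}$ are at mutual distance more than $\delta_n/6$ in $\T$.
\end{lem}

\begin{proof}
Given $\delta_n$, let $\delta=\delta_n/6$ and $\Phi(\theta)=\max(0,\min(\la\theta\ra,2\delta-\la\theta\ra))$. This function is $1$-Lipschitz and equals $\la\theta\ra$ when $\la\theta\ra\leq\delta$. So
$$\Phi(\theta+\theta')\leq\Phi(\theta)+\Phi(\theta')\quad\text{whenever }\la\theta'\ra\leq\delta.$$
By Lemma \ref{words}, some word of length $O(\delta^{-\sigma_1})$ has rotation number in $[\delta/2,3\delta/2]$ modulo $1$. Thus, for a fixed $c>0$, there are nonempty words with $\Phi(\rho(w))\geq c\,\delta^{1+\sigma_1}|w|$. Let $w$ be a shortest one.

Suppose that two positions of $w$ satisfy $\la\theta_j-\theta_i\ra\leq\delta$, with $i<j$. Split $w$ into the word $f_{i+1},\dots,f_j$ and the word formed by the other letters. Both are nonempty, and by subadditivity one of them satisfies the same inequality as $w$. This contradicts minimality.

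So the positions are separated, and in particular $|w|\leq1/\delta$. Set $\delta_{n+1}=\la\rho(w)\ra$. Then $c\,\delta^{1+\sigma_1}|w|\leq\delta_{n+1}<2\delta$. Replacing every letter by its inverse if necessary, we have $\rho(w)=\delta_{n+1}$ modulo $1$.
\end{proof}

Let $J_n(t)=H^{-1}\big([t-\delta_n/2,t+\delta_n/2)\big)$. If $\theta_i$ are the positions of $w_{n+1}$, the intervals $J_n(t+\theta_i)$ cover each point of $\T$ at most $7$ times. So
\begin{equation}\label{seven}
\sum_i|J_n(t+\theta_i)|\leq7.
\end{equation}

\begin{lem}\label{decay}
There is $\vartheta<1$ such that $|J_{n+1}(t)|\leq\vartheta|J_n(t)|$ for all $n$ and $t$. In particular $H$ is a homeomorphism.
\end{lem}

\begin{proof}
Let $w=w_{n+1}$ and $I=J_{n+1}(t)$. The intervals $w^{-1}(I)$, $I$, $w(I)$ are disjoint and contained in $J_n(t)$. By \eqref{dist} and \eqref{seven}, $|w(I)|/|I|\asymp|I|/|w^{-1}(I)|$. So one of the two neighbors of $I$ has length $\gg|I|$, which gives the inequality. The fiber $H^{-1}(t)$ lies in every $J_n(t)$, so it is a point.
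\end{proof}

It follows that all words commute. We set
$$\phi=H^{-1},\qquad\ell_n(t)=\phi(t+\delta_n)-\phi(t),\qquad M_n=\max\ell_n.$$
Since $\int_0^1\ell_n=\delta_n$, we have $\delta_n\leq M_n\leq\vartheta^n$. We call a word \emph{$n$-admissible} if its positions satisfy $\sum_i\ell_n(t+\theta_i)\leq7/(1-\vartheta)$ for all $t$. By \eqref{seven}, $w_n$ and $w_{n+1}$ are $n$-admissible.

\begin{lem}\label{transport}
For all $t,t'$ and $n\geq1$ there is an $n$-admissible word $g$ with $\la t+\rho(g)-t'\ra\leq\delta_n$.
\end{lem}

\begin{proof}
By successive divisions, $t'-t$ is within $\delta_n$ of $\sum_{j=1}^na_j\delta_j$ modulo $1$, with integers $0\leq a_j\leq\delta_{j-1}/\delta_j$. Let $g$ be the concatenation of the blocks $w_j^{a_j}$. The positions in block $j$ have the form $\theta+\theta_i+b\delta_j$, where $\theta$ is fixed, $\theta_i$ is a position of $w_j$, and $0\leq b<a_j$. For every $y$,
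$$\sum_i\sum_{b<a_j}\ell_n(y+\theta_i+b\delta_j)\leq\vartheta^{n-j}\sum_i\sum_{b<a_j}\ell_j(y+\theta_i+b\delta_j)\leq\vartheta^{n-j}\sum_i\ell_{j-1}(y+\theta_i).$$
The last expression is at most $7\vartheta^{n-j}$. Summing over $j$ shows that $g$ is admissible.
\end{proof}

\subsection{The case $k>2$: passing from one scale to the next}

Let $n$ be large. We drop the index $n$ from $\delta_n,\ell_n,M_n,w_n$ and from the term ``admissible''. Set
$$\tau=\min(1,k-2),\qquad\gamma=\tau/2,\qquad a(t)=\ell(t+\delta)/\ell(t).$$
The number $a(t)$ is a value of $w'$ on $\phi([t,t+\delta])$. By \eqref{dist}, admissible words and their initial segments have bounded distortion on $\phi([t-6\delta,t+6\delta])$. Hence $a(t')\asymp a(t)$ if $|t-t'|\leq\delta$, and $a(t+\rho(g))\asymp a(t)$ if $g$ is admissible. Since $w'$ takes the value $1$, Lemma \ref{transport} gives $a\asymp1$ and $w'\asymp1$ everywhere.

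Fix $t$ and $x=\phi(t)$, and use the chart $z\mapsto x+\ell(t)z$. In this chart $\phi([t-6\delta,t+6\delta])$ is an interval $Z$ of bounded length. For an admissible word $g$ of length $p$, put $x_i=g_i(x)$, $l_i=g_i'(x)\ell(t)$ and
$$G_i(z)=\frac{g_i(x+\ell(t)z)-x_i}{l_i},\qquad F_i(z)=\frac{f_{i+1}(x_i+l_iz)-x_{i+1}}{l_{i+1}}.$$
Then $G_0=Id$ and $G_{i+1}=F_i\circ G_i$. By bounded distortion, $G_i(z)/z\asymp1$ on $Z$ and $l_i\asymp\ell(t+\theta_i)$. Thus $l_i\ll M$ and $\sum_{i<p}l_i\ll1$.

For bounded $z$, Taylor's formula gives $F_i(z)=z+c_iz^2+O(l_i^{1+\tau}|z|^{2+\tau})$ with $c_i=O(l_i)$. Hence $1/F_i(z)=1/z-c_i+O(l_i^{1+\tau})$. Summing over $i$, we obtain
\begin{equation}\label{mob}
\frac1{G_i(z)}=\frac1z-\beta_i+O(M^\tau)\quad(z\in Z\setminus\{0\}),\qquad\beta_i=\sum_{j<i}c_j.
\end{equation}
In particular $1-\beta_iz\asymp1$ on $Z$. So $G_i$ is within $O(M^\tau)$ of the M\"obius map $z/(1-\beta_iz)$, whose derivative is $\asymp1$ on $Z$.

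\begin{lem}\label{affine}
We have $w'=1+O(M^\gamma)$. For every admissible word, $\beta_i=O(M^\gamma)$ and $G_i(z)=z(1+O(M^\gamma))$ for $|z|\leq5$.
\end{lem}

\begin{proof}
The quantity
$$X(t)=(1+a(t-\delta))(1+1/a(t))$$
is a cross-ratio of the four points $\phi(t+j\delta)$, $-1\leq j\leq2$. In the chart, their mutual distances are $\asymp1$. By \eqref{mob}, $X(t+\rho(g))=X(t)+O(M^\tau)$ for admissible $g$.

Next, $w$ is admissible and $w'\asymp1$. So in the chart $w$ is within $O(M^\tau)$ of a M\"obius map $\mathfrak m$ with derivative $\asymp1$ on $Z$. The cross-ratio of $z,\mathfrak mz,\mathfrak m^2z,\mathfrak m^3z$ does not depend on $z$. Hence $X(t')=X(t)+O(M^\tau)$ for $|t'-t|\leq\delta$. By Lemma \ref{transport}, $\osc X\ll M^\tau$.

At a minimum of $\ell$ we have $X\leq4$. Let $y=\max a$ or $y=\min a$. Choosing $t$ with $a(t-\delta)=y$ in the first case, and $a(t)=y$ in the second, we get
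$$X(t)\geq(1+y)(1+1/y)=4+(y-1)^2/y.$$
Therefore $a=1+O(M^\gamma)$, and $Z\supset[-5,5]$.

The point $\phi(t-\delta)$ has coordinate $z_-=-1+O(M^\gamma)$, and $-G_i(1)/G_i(z_-)$ is a value of $a$. So $1/G_i(1)+1/G_i(z_-)=O(M^\gamma)$. By \eqref{mob}, this gives $\beta_i=O(M^\gamma)$, and then the estimate on $G_i$. Finally, for $g=w$ we have $G_p(1)=a(t)/w'(x)$, which gives the estimate on $w'$.
\end{proof}

Define $b_n>0$ by $\delta_{n+1}=\delta_n^{1+b_n}$. By Lemma \ref{conv}, $b_n\leq\bar b:=\sigma_1+1$ for large $n$. Let $\chi=k-1-\sigma_1>0$. The next lemma is a sharpened analogue of Yoccoz's recursion \cite{Yo}.

\begin{lem}\label{recursion}
Uniformly in $t$,
$$\frac{\ell_{n+1}(t)}{\ell_n(t)}=\delta_n^{b_n}\big(1+O(M_n^\gamma)\big)+O\big(M_n^{b_n+\chi}\big).$$
\end{lem}

\begin{proof}
Write $b=b_n$, $v=\ell_{n+1}/\ell_n$ and $E=M^{b+\chi}$. Let $g=w_{n+1}$ and $p=|g|$. By Lemma \ref{conv} and $\delta\leq M\leq1$,
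$$p\delta\ll\min(1,\delta^{1+b-\sigma_1})\leq M^{1+b-\sigma_1}.$$
The mean over $t$ of $\sum_{i<p}\ell(t+\theta_i)^{k-1}$ is at most $p\delta M^{k-2}\ll E$. So we can choose the base point $x=\phi(t_0)$ of the chart in such a way that
\begin{equation}\label{average}
\sum_{i<p}l_i^{k-1}\ll E.
\end{equation}

\emph{Step 1: $G_p$ is close to a polynomial.} Let $P_i$ be the Taylor polynomial of $F_i$ at $0$ of degree $\lfloor k\rfloor$, and let $Q_i=P_{i-1}\circ\dots\circ P_0$. For complex $z\neq0$ with $l_i|z|$ small, we have $1/P_i(z)=1/z-c_i+O(l_i^2|z|)$.

Let $R=cM^{-\gamma}$, with $c>0$ small and fixed. We claim that $0<|Q_i(z)|\leq2|z|$ for $0<|z|\leq R$ and $i\leq p$. Indeed, if this holds for the indices less than $i$, then
$$\Big|\frac1{Q_i(z)}-\frac1z\Big|\leq|\beta_i|+O(MR)\ll M^\gamma,$$
because $\gamma\leq1/2$. For small $c$ the left side is thus at most $1/(2R)$, and the claim follows.

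Fix an integer $d$ with $\gamma d\geq\bar b+\chi$. By Cauchy's estimates, on $[-3,3]$ the map $Q_p$ differs from its Taylor polynomial of degree $d$ by $O(R^{-d})=O(E)$.

On $[-6,6]$ we have $|F_i-P_i|\ll l_i^{k-1}$ and $|P_i'|\leq1+O(l_i)$. For $|z|\leq3$, the points $G_i(z)$ and $Q_i(z)$ stay in this interval. Since $\sum l_i\ll1$, the bound \eqref{average} gives $|G_p-Q_p|\ll E$ on $[-3,3]$.

\emph{Step 2: the displacement of $g$ is almost constant.} In the chart, $g-Id$ becomes
$$V(z)=v(t_0)+g'(x)G_p(z)-z,$$
and $g'(x)\asymp\ell(t_0+\delta_{n+1})/\ell(t_0)\asymp1$. By Step 1, $V=\Pi+O(E)$ on $[-3,3]$, where $\Pi$ is a real polynomial of degree at most $d$.

Since $g$ and $w$ commute, Lemma \ref{affine} gives
$$g(wy)-wy=w(gy)-w(y)=(1+O(M^\gamma))(gy-y).$$
In the chart, $w$ is $z\mapsto z+1+O(M^\gamma)$. Let $\|\cdot\|$ be the supremum norm on $[-3,3]$. Using $\|\Pi'\|\ll\|\Pi\|$, we find
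$$\Pi(z+1)-\Pi(z)=O(M^\gamma\|\Pi\|+E)\qquad(0\leq z\leq1).$$
On the finite dimensional space of polynomials of degree at most $d$, the left side vanishes only for constants. Hence $\|\Pi-\Pi(0)\|\ll M^\gamma\|\Pi\|+E$. As $M$ is small, we conclude that $V=v(t_0)(1+O(M^\gamma))+O(E)$ on $[-3,3]$.

For $|t-t_0|\leq\delta$ we have $\ell(t)/\ell(t_0)=1+O(M^\gamma)$, because $w-Id$ has derivative $O(M^\gamma)$. So for these $t$,
\begin{equation}\label{vconst}
v(t)=v(t_0)(1+O(M^\gamma))+O(E).
\end{equation}

\emph{Step 3: conclusion.} For any admissible word $\tilde g$ and any $t$, Lemma \ref{affine} in the chart at $t$ gives
$$v(t+\rho(\tilde g))=\frac{G(v(t))}{G(1)}=v(t)(1+O(M^\gamma)),$$
where $G$ is the rescaled map of $\tilde g$. By Lemma \ref{transport}, \eqref{vconst} therefore holds for every $t$. Since $\int_0^1\ell_{n+1}=\delta^b\int_0^1\ell_n$, the function $v$ takes the value $\delta^b$, and the lemma follows.
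\end{proof}

\begin{proof}[End of the proof of Proposition \ref{global}]
Let $U_n=M_n/\delta_n\geq1$, and call $n$ \emph{good} if $U_n^{\bar b}M_n^{\chi/2}\leq1$. If $n$ is large and good, then $M_n^{b_n+\chi}\leq\delta_n^{b_n}M_n^{\chi/2}$. With $\gamma'=\min(\gamma,\chi/2)$, Lemma \ref{recursion} becomes
\begin{equation}\label{good}
\frac{\ell_{n+1}}{\delta_{n+1}}=\frac{\ell_n}{\delta_n}\big(1+O(M_n^{\gamma'})\big).
\end{equation}
Then $U_{n+1}\leq(1+o(1))U_n$ and $M_{n+1}\leq M_n/2$, so $n+1$ is good.

Suppose that no large $n$ is good. Then $\delta_n<M_n^{1+c}$ with $c=\chi/(2\bar b)$. Using this and $\delta_n^{b_n}\leq1/3$ in Lemma \ref{recursion}, we get for large $n$
$$\frac{M_{n+1}}{M_n^{1+(1+c/2)b_n}}\leq(1+o(1))\,3^{-c/(2+2c)}+O(M_n^{\chi/2})\leq1.$$
By convexity, there is $c'>0$ such that $1+(1+c/2)b\geq(1+b)^{1+c'}$ for $0\leq b\leq\bar b$. Hence
$$\frac{|\ln M_{n+1}|}{|\ln M_n|}\geq\Big(\frac{|\ln\delta_{n+1}|}{|\ln\delta_n|}\Big)^{1+c'}$$
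for all large $n$. This is incompatible with $M_n\geq\delta_n\to0$.

So \eqref{good} holds for all large $n$. Since $M_n\leq\vartheta^n$, the difference quotients $\ell_n/\delta_n$ converge uniformly to a positive continuous function, which must be $\phi'$. Moreover $M_n=O(\delta_n)$ and $\|\phi'-\ell_n/\delta_n\|_0=O(\delta_n^{\gamma'})$.

If $\delta_{n+1}\leq|t-t'|\leq\delta_n$, then $\ell_n(t')/\ell_n(t)=1+O(M_n^\gamma)$. Hence
$$|\phi'(t)-\phi'(t')|=O(\delta_n^{\gamma'})=O\big(|t-t'|^{\gamma'/(1+\bar b)}\big).$$
Thus $\phi'$ is positive and H\"older, and so is $H'$.
\end{proof}

\section{Proof of Theorem \ref{stab}}

\subsection{Preliminaries}

Let $f$ be as in Theorem \ref{main} and let $H\in\mathcal H$. We set
$$e=D(H),\qquad\ep=\|d_k(f,r_\alpha)\|_{L^2(\Omega)}\ll1.$$
To a diffeomorphism $h$ we associate
$$F=hfh^{-1}=r_\alpha+\zeta,\qquad G=H\circ h^{-1}=Id+\eta+\text{constant},\qquad\int_\T\eta\,dx=0,$$
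and
\begin{equation}\label{Edef}
\mathcal E=G\circ F-G-\alpha=\zeta+\eta\circ F-\eta.
\end{equation}
The function $\eta$ is deterministic. The random variables $\|\zeta\|_0$ and $\|\mathcal E\|_0$ have $L^2$ norms $D(h)$ and $e$. We write $\Theta_Q(y)=Q(1+Q^2y^2)^{-2}$. Although $\eta$ is not smooth, the monotonicity of $G$ allows us to control it.

\begin{lem}\label{apriori}
For $Q\geq2$,
\begin{align}
\|S_Q\eta\|_0&\ll Q^{\sigma_1}(e+D(h))(1+Q\|\eta\|_0),\label{low}\\
\|\eta\|_0&\ll(e+D(h))^{1/(1+\sigma_1)}.\label{all}
\end{align}
\end{lem}

\begin{proof}
We have $\eta\circ r_\alpha-\eta=\mathcal E-(G\circ F-G\circ r_\alpha)$. By monotonicity,
$$|G\circ F-G\circ r_\alpha|(y)\leq G(y+\alpha+\|\zeta\|_0)-G(y+\alpha-\|\zeta\|_0).$$
Since $|K_Q|\ll\Theta_Q$ and $(\Theta_Q*G)'\ll1+Q\|\eta\|_0$, it follows that
$$\|(S_Q\eta)\circ r_\alpha-S_Q\eta\|_0\ll\|\mathcal E\|_0+\|\zeta\|_0(1+Q\|\eta\|_0).$$
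Lemma \ref{cohom} now gives \eqref{low}.

Fix $L$ with $\int_{|y|>L}|K|\leq1/4$. Since $Id+\eta$ is nondecreasing, $\eta$ stays within $2L/Q$ of its maximum on some interval of length $2L/Q$. The same is true for its minimum. Evaluating $S_Q\eta$ at the midpoints of these intervals gives
$$\|\eta\|_0\leq2\|S_Q\eta\|_0+O(1/Q).$$
Insert \eqref{low} with $Q=c(e+D(h))^{-1/(1+\sigma_1)}$. For small fixed $c$, the term containing $\|\eta\|_0$ on the right can be absorbed, and \eqref{all} follows. If this $Q$ is less than $2$, then \eqref{all} follows from $\|\eta\|_0\leq1$. If $e+D(h)=0$, let $Q\to\infty$.
\end{proof}

\subsection{First conjugation}

Fix $\Lambda\geq2$, $\kappa\in(0,1)$ and $m=\lceil k/\kappa\rceil$. Implicit constants may now depend on these numbers, but not on $N$. For smooth $h$ set
$$[h]_N=\max_{j=0,\dots,m}N^{-j}\|h'-1\|_j.$$

\begin{lem}\label{step}
Let $N\geq2$ and $Q=N^{1+\kappa}$. Assume that $h'\geq1/\Lambda$ and $[h]_N\leq\Lambda$. Let $\ep'=\ep+[h]_N$ and
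$$h_+=h+(S_Q\eta)\circ h.$$
Then $\osc(H-h_+)\ll\|\eta\|_0$, and $\|h_+-h\|_j\ll Q^j\|S_Q\eta\|_0$ for $0\leq j\leq m+1$. Moreover
$$D(h_+)\leq(1+\xi)e+O\Big(\ep'N^{-k}+Q\|\eta\|_0\big(D(h)+\ep'N^{-k}\big)\Big).$$
\end{lem}

\begin{proof}
The first bound holds because $H-h_+=(\eta-S_Q\eta)\circ h+\text{constant}$. The second follows from Bernstein's inequality and the chain rule.

For the third, \eqref{Edef} gives the identity
\begin{equation}\label{identity}
(h_+\circ f-h_+-\alpha)\circ h^{-1}=S_Q\mathcal E+(\zeta-S_Q\zeta)+\mathcal R,
\end{equation}
where $\mathcal R=(S_Q\eta)\circ F-S_Q(\eta\circ F)$. The first term has norm at most $(1+\xi)\|\mathcal E\|_0$.

To bound the second term, let $d=d_k(f,r_\alpha)+[h]_N$, $\tilde f=S_Nf$ and $h\tilde fh^{-1}=r_\alpha+\tilde\zeta$. For $j=0,1$ we have $\|f-\tilde f\|_j\ll dN^{j-k}$. Since $\|h''\|_0\ll N$, this gives $\|\zeta-\tilde\zeta\|_j\ll dN^{j-k}$. Next,
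$$\tilde\zeta'\circ h=\frac{((h'-1)\circ\tilde f)\,\tilde f'+(\tilde f'-1)-(h'-1)}{h'}.$$
For $j\leq m$, the functions $h'-1$ and $\tilde f'-1$ have $C^j$ norm $O(dN^j)$, and $d\ll1$. The chain rule therefore gives $\|\tilde\zeta'\|_m\ll dN^m$. As $\kappa m\geq k$, we obtain
$$\|\zeta-S_Q\zeta\|_j\ll dN^{j-k}+Q^{j-m-1}dN^m\ll dQ^jN^{-k}\qquad(j=0,1).$$
In particular $\|\zeta'\|_0\ll Q(\|\zeta\|_0+dN^{-k})$.

For the last term, a change of variable gives
$$\mathcal R(y)=\int_\R\Big[K_Q(F(y)-F(z))F'(z)-K_Q(y-z)\Big]\eta(F(z))\,dz.$$
Both $F'(z)$ and $(F(y)-F(z))/(y-z)$ are $\asymp1$, and both are within $\|\zeta'\|_0$ of $1$. Since $K$ is a Schwartz function, the bracket is $O(\|\zeta'\|_0\Theta_Q(y-z))$. Hence $\|\mathcal R\|_0\ll\|\zeta'\|_0\|\eta\|_0$.

Insert these bounds in \eqref{identity} and take $L^2(\Omega)$ norms.
\end{proof}

\subsection{KAM iteration}

Let $\omega>0$ be small enough that $k_1/(1+\sigma_1)\geq1+\omega$. Set $J=\lceil4k/\omega\rceil$, and choose $\kappa\in(0,1)$ such that
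\begin{equation}\label{kappa}
\begin{gathered}
(1+\kappa)^{J+1}(1+\omega/2)<1+\omega,\qquad k\kappa<\omega/4,\\
(1+\kappa)k_1<k,\qquad(1+\kappa)(s+\sigma_1)<k_1.
\end{gathered}
\end{equation}
This fixes $m$, independently of $\Lambda$.

\begin{prop}\label{kam}
For every $\Lambda\geq2$ there is $N_*$ such that the following holds for $N\geq N_*$. Assume that a smooth diffeomorphism $h_0$ satisfies
$$h_0'\geq2/\Lambda,\qquad[h_0]_N\leq\Lambda/2,\qquad\osc(H-h_0)\leq N^{-1-\omega}.$$
Then there is $h\in\Diff^s(\T)$ such that
$$h'\geq1/\Lambda,\qquad D(h)\leq(1+2\xi)e,\qquad d_s(h,h_0)\leq C_N(\ep+[h_0]_N).$$
The constants $N_*$ and $C_N$ do not depend on $f$, $H$ or $h_0$.
\end{prop}

\begin{proof}
Let $N_n=N^{(1+\kappa)^n}$ and $\tau_n=\min(k_1,n\omega/4)$, so that $\tau_n=k_1$ for $n\geq J$. Given $h_0,\dots,h_n$, let $\eta_n$ be the function associated to $h_n$, and set
$$\ep_n=\ep+\max_{i\leq n}[h_i]_{N_i}.$$
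If $\ep_nN_n^{-\tau_n}\leq e$, we stop. Otherwise we put $h_{n+1}=h_n+(S_{N_{n+1}}\eta_n)\circ h_n$. For $N$ large, we prove the following by induction:
\begin{itemize}
\item[(a)] $h_n'\geq1/\Lambda$ and $[h_n]_{N_n}\leq\Lambda$;
\item[(b)] $D(h_n)\leq(1+2\xi)\max(e,\ep_nN_n^{-\tau_n})$;
\item[(c)] if we do not stop at step $n$, then $\|\eta_n\|_0\leq N_{n+1}^{-1-\omega/2}$.
\end{itemize}
For $n=0$, (a) is assumed. Property (b) holds because $D(h_0)\leq\ep+\osc(h_0-Id)\leq\ep_0$.

Assume (a) and (b) up to $n$ and (c) up to $n-1$, and suppose that we do not stop at step $n$. Then
\begin{equation}\label{running}
e+D(h_n)\leq3\ep_nN_n^{-\tau_n},\qquad\ep_n\ll1.
\end{equation}
If $n\leq J$, Lemma \ref{step} gives $\|\eta_n\|_0\leq C^JN^{-1-\omega}$. If $n>J$, then \eqref{all} and \eqref{running} give $\|\eta_n\|_0\ll N_n^{-1-\omega}$. In both cases (c) follows from the first condition in \eqref{kappa}.

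By (c) and Lemma \ref{step}, for $i\leq n$ and $j\leq m$,
$$\|h_{i+1}'-h_i'\|_j\ll N_{i+1}^{j-\omega/2}.$$
The sum $\sum_iN_{i+1}^{-\omega/2}$ tends to $0$ as $N\to\infty$, so (a) holds for $n+1$. The same lemma and \eqref{running} give
$$D(h_{n+1})\leq(1+\xi)e+O\big(\ep_nN_n^{-k}+\ep_nN_{n+1}^{-\omega/2}N_n^{-\tau_n}\big).$$
By the second and third conditions in \eqref{kappa}, the error term is $O(\ep_nN_{n+1}^{-\tau_{n+1}-c})$ for a fixed $c>0$. It is thus at most $\xi\ep_{n+1}N_{n+1}^{-\tau_{n+1}}$, which proves (b) for $n+1$.

We now bound the conjugacies. By \eqref{low}, (c) and \eqref{running},
$$\|S_{N_{n+1}}\eta_n\|_0\ll N_{n+1}^{\sigma_1}\ep_nN_n^{-\tau_n}.$$
Let $a_n=N_{n+1}^{s+\sigma_1}N_n^{-\tau_n}$. Since $s>1$, Lemma \ref{step} yields
$$d_s(h_{n+1},h_n)\ll a_n\ep_n,\qquad\ep_{n+1}\leq\ep_n(1+O(a_n)).$$
The series $\sum a_n$ converges by the last condition in \eqref{kappa}. Hence $\sum_nd_s(h_{n+1},h_n)\leq C_N\ep_0$.

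If the process stops at step $n$, take $h=h_n$ and use (b). Otherwise $e=0$, and $h_n$ converges in $C^s$ to a diffeomorphism $h$ with $D(h)=0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{stab}]
We claim that there is $C$ such that, for every pair $(f,H)$, some $h$ satisfies \eqref{bounds} and $D(h)\leq(1+2\xi)D(H)$. Since $\xi$ is arbitrary, this implies the theorem when $\inf D>0$. When $\inf D=0$, apply the claim to a minimizing sequence and use the Arzel\`a--Ascoli theorem.

Suppose that the claim fails. For each $j\geq1$ let $(f_j,H_j)$ be a counterexample with $C=j$, normalized by $H_j(0)=0$. Let $e^{(j)}$ and $\ep^{(j)}$ be the corresponding values of $e$ and $\ep$. Since $h=Id$ does not work, $e^{(j)}\leq\ep^{(j)}$. Passing to a subsequence, we assume that these numbers converge to $e^*\leq\ep^*$. There are three cases.

\emph{Case 1: $e^*>0$.} Lemma \ref{soft} with $t=\xi e^*/2$ provides, for large $j$, diffeomorphisms with defect at most $(1+2\xi)e^{(j)}$. They are bounded in $C^s$ and their derivatives are bounded below. Since $\ep^*>0$, they satisfy \eqref{bounds} with a fixed $C$, a contradiction.

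\emph{Case 2: $\ep^*=0$.} By \eqref{all} with $h=Id$, we have $\osc(H_j-Id)\to0$. Proposition \ref{kam} with $h_0=Id$, $\Lambda=2$ and $N=N_*$ applies for large $j$. As $[Id]_N=0$, it gives $d_s(h,Id)\leq C_N\ep^{(j)}$, a contradiction.

\emph{Case 3: $e^*=0<\ep^*$.} We may assume that the laws of the $f_j$ converge weakly on the compact space $\mathcal B$ modulo integer translations, and that the measures $dH_j$ converge weakly to a probability $\mu$ on $\T$. Let $\mathcal F$ be the support of the limit law. The rotation number is continuous, so the limit law is of type $(A,\sigma)$. Hence $\mathcal F$ satisfies the arithmetic hypothesis of Proposition \ref{global}.

Let $g\in\mathcal F$. For large $j$, each neighborhood of $g$ contains $f_j$ with probability bounded below. Since $e^{(j)}\to0$, Markov's inequality gives realizations $g_j\to g$ such that $\|H_j\circ g_j-H_j-\rho(g_j)\|_0\to0$. Differentiating in the sense of distributions shows that $g$ preserves $\mu$.

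By Proposition \ref{global}, the distribution function $H_\infty$ of $\mu$ is a $C^{1+2\omega}$ diffeomorphism for some $\omega>0$, which we take small. In particular $H_j\to H_\infty$ uniformly. Choose $\kappa$ and $m$ for this $\omega$ as in \eqref{kappa}, and let $h_0=S_NH_\infty$. Then $[h_0]_N$ is bounded independently of $N$, $h_0'\to H_\infty'$ uniformly as $N\to\infty$, and
$$\|H_\infty-h_0\|_0=O(N^{-1-2\omega}).$$
So we can fix $\Lambda$, and then $N$, such that Proposition \ref{kam} applies to $(f_j,H_j)$ for all large $j$. The resulting diffeomorphisms are bounded in $C^s$ and have derivatives at least $1/\Lambda$. Since $\ep^*>0$, this is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comm}]
Let $f$ be uniformly distributed on $\{f_1,\dots,f_m\}$. Its rotation number is of type $(A/\sqrt m,\sigma)$. Commuting maps have a common invariant probability, which has no atoms by the diophantine condition. Its distribution function $H$ satisfies $D(H)=0$. For each $s\in(1,k-\sigma)$, Theorem \ref{stab} then gives a $C^s$ conjugacy to rotations. These rotations generate a dense subgroup, so the conjugacy is unique up to an additive constant, and does not depend on $s$.
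\end{proof}

\section{Proof of Proposition \ref{optimal}}\label{secopt}

(i) Let $\zeta\geq0$ be smooth and periodic, with $\min\zeta=0$ and $\zeta\not\equiv0$. Let $g=Id+t\zeta$ with $t>0$ small, and let $\beta$ be uniform on $[0,1]$. Independently of $\beta$, take $f=r_\beta$ or $f=r_\beta gr_{-\beta}$, each with probability $1/2$. Then $\E[\la q\alpha\ra^2]=1/24$ for all $q\geq1$. The Lebesgue measure is stationary, and
$$\lambda=\frac12\int_\T\ln(1+t\zeta')\,dx\sim-\frac{t^2}4\int_\T\zeta'^2dx\qquad(t\to0).$$
Let $x_0$ be a maximum point of $\zeta$. In the second alternative $\alpha=0$, and for any $H\in\mathcal H$,
$$\|H\circ f-H\|_0\geq H(x_0+\beta+t\max\zeta)-H(x_0+\beta).$$
The mean of the right side over $\beta$ is $t\max\zeta$. Hence $D(H)^2\geq\frac12t^2(\max\zeta)^2$, and
$$\liminf_{t\to0}\ \inf_H\frac{D(H)^2}{|\lambda|}\geq\frac{2(\max\zeta)^2}{\int_\T\zeta'^2dx}.$$
The right side tends to $1/2$ when $\zeta$ tends to $x\mapsto\la x\ra$ in the Sobolev norm $W^{1,2}$.

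\medskip

(ii) Let $q\geq2$ and $\alpha=(j+\beta)/q$, where $j$ and $\beta$ are independent and uniform on $\{0,\dots,q-1\}$ and $[0,q^{-\sigma}]$ respectively. Let $p\geq1$. If $q$ does not divide $p$, then $\E[e^{2i\pi p\alpha}]=0$, so $\E[\la p\alpha\ra^2]\geq1/(2\pi^2)$. If $p=lq$, then $p\alpha=l\beta$ modulo $1$, so $\E[\la p\alpha\ra^2]\gg\min(1,lq^{-\sigma})^2\geq p^{-2\sigma}$. Thus $\alpha$ is of type $(A,\sigma)$ with an absolute constant $A$.

Set
$$b=\tfrac1{10}\min(1,q^{1+\sigma-k}),\qquad h_q(x)=x+\frac bq\sin(2\pi qx),\qquad f=h_q^{-1}r_\alpha h_q.$$
Then $\lambda=0$. Let $\hat h(y)=y+b\sin(2\pi y)$. The function $\hat h^{-1}r_\beta\hat h-r_\beta$ depends smoothly on $(b,\beta)$ and vanishes when $b\beta=0$, so it is $O(b\beta)$ in every $C^n$ norm. Since $h_q$ commutes with $r_{1/q}$, rescaling gives
$$d_k(f,r_\alpha)\ll q^{k-1}b\,q^{-\sigma}\ll1.$$
Also $f'\asymp1$, so $f\in\mathcal B_k(B)$ with $B$ independent of $q$. Up to an additive constant, $h_q$ is the only conjugacy of $f$ to rotations. Finally $\|h_q'\|_{s-1}\gg b\,q^{s-1}$, which tends to infinity when $s>\max(1,k-\sigma)$.\qed

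\end{document}
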